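\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\h}{{\mathcal H}}
\newcommand{\E}{{\mathcal E}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Taylor--Couette flows]{A Romanov theorem for Taylor--Couette flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the circular Couette flow between two rotating no-slip cylinders of radii $R_1<R_2\leq 2R_1$ is stable under two-dimensional perturbations at every Reynolds number. For arbitrary radii, we prove linear stability of all angular modes $|k|\neq1$ at every Reynolds number, and of the modes $k=\pm1$ when the circulation Reynolds number is at least $500$.
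\end{abstract}
\keywords{multiplier method, Taylor--Couette flow, Orr--Sommerfeld equation}
\maketitle
{\footnotesize\tableofcontents}

\section{Introduction}

\subsection{The origin of the problem}

Let a viscous incompressible fluid fill the gap between two coaxial cylinders, which rotate with angular velocities $\Omega_1,\Omega_2\in\R$. Its two-dimensional motions obey the Navier--Stokes equation in the annulus $\mathcal A=\{x\in\R^2;\ R_1<|x|<R_2\}$,
\begin{equation}\label{eq.NS}
\partial_tv+v\cdot\nabla v+\nabla\Pi=\nu\Delta v,\qquad \operatorname{div}v=0,\qquad v=\Omega_jx^\perp\ \text{ for }|x|=R_j,
\end{equation}
where $x^\perp=(-x_2,x_1)$. This equation has an explicit stationary solution, the {\it Taylor--Couette flow}
$$V(x)=\Big(A+\frac{B}{|x|^2}\Big)x^\perp,\qquad A=\frac{\Omega_2R_2^2-\Omega_1R_1^2}{R_2^2-R_1^2},\quad B=\frac{(\Omega_1-\Omega_2)R_1^2R_2^2}{R_2^2-R_1^2}.$$
We call $\alpha=|B|/\nu$ the {\it circulation Reynolds number}. The linearization of \eqref{eq.NS} at $V$ is $\partial_tu=-\h u$, with
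\begin{equation}
\h u=\mathbb P\big(-\nu\Delta u+V\cdot\nabla u+u\cdot\nabla V\big),\qquad D(\h)=H^2\cap H^1_0\cap L^2_\sigma(\mathcal A),
\end{equation}
where $\mathbb P$ is the Leray projection on the space $L^2_\sigma(\mathcal A)$ of solenoidal fields tangent to the boundary.

Since the work of G.~I. Taylor \cite{Taylor}, it is known that $V$ can lose its stability to three-dimensional perturbations. In two dimensions it is expected to be stable at all Reynolds numbers. The question is whether $\h$ can have an eigenvalue with non-positive real part. The vorticity of $V$ is constant, so there is no inviscid instability. This does not answer the question, because viscosity and no-slip walls can destabilize a flow, as they do for the plane Poiseuille flow \cite{DR}. Moreover, $V$ does become unstable in two dimensions when a radial flux through the walls is added \cite{GDS,IM}.

\subsection{About stability at all Reynolds numbers}

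The model result is the theorem of V.~A. Romanov \cite{Romanov}: the plane Couette flow between no-slip walls is linearly stable at all Reynolds numbers. Its proof, like the high Reynolds number estimates of Q.~Chen, T.~Li, D.~Wei and Z.~Zhang \cite{CLWZ}, uses information on the zeros of a primitive of the Airy function. In the annulus, this single function is replaced by integrals of Bessel functions whose complex order depends on the Reynolds number.

For the Taylor--Couette flow, the energy method gives stability at small Reynolds numbers; see \cite{DR}, and \cite{BGH,LZ} for recent results of this type. An operator-theoretic approach to the two-dimensional problem was proposed by H.~N. Ali and I.~H. Herron \cite{AH}; to our knowledge it requires the vorticity of the perturbation to vanish on one wall. X.~An, T.~He and T.~Li \cite{AHL} proved nonlinear stability at high Reynolds numbers when it vanishes on both walls. In the exterior of a no-slip disk, Y.~Maekawa \cite{Maekawa} proved stability for small $\alpha$; see also \cite{Higaki,LZZ}. We are not aware of any pair of radii for which stability at all Reynolds numbers has been proved with two no-slip walls.

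Our approach comes from the work of W.~Deng \cite{Deng} on the Oseen vortices in the whole plane. There, the change of variable $r=e^t$ and a weight reduce each angular mode to a Schr\"odinger operator whose imaginary potential changes sign once, perturbed by a non-local term. A global multiplier is adapted to the change of sign. The non-local term is too large to be absorbed by the final estimate, so it is followed through the multiplier computation. This gives resolvent estimates for $|k|\geq k_0$; the remaining modes were treated in \cite{LWZ}.

The present paper applies this scheme to $\h$. Here the non-local term is created by the no-slip condition, and all constants have to be explicit.

\section{Statement of the result}

\subsection{The theorem}

The operator $\h$ has compact resolvent and commutes with rotations. For $k\in\Z$, let $X_k$ be the space of fields in $L^2_\sigma(\mathcal A)$ of the form $\big(u_r(r){\bf e}_r+u_\theta(r){\bf e}_\theta\big)e^{ik\theta}$. The spectrum of $\h$ is the union of its eigenvalues in the invariant spaces $X_k$.

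\begin{thm}\label{thm.result}
Let $0<R_1<R_2$, $\nu>0$, $\Omega_1,\Omega_2\in\R$ and $k\in\Z$. Assume that at least one of the following conditions holds:
$${\rm(i)}\ \ R_2\leq 2R_1,\qquad\qquad {\rm(ii)}\ \ |k|\neq1,\qquad\qquad {\rm(iii)}\ \ \alpha\geq500.$$
Then every eigenvalue of $\h$ in $X_k$ has positive real part. In particular, if $R_2\leq2R_1$, the spectrum of $\h$ lies in $\{z\in\C;\ \re z>0\}$ for every Reynolds number.
\end{thm}

Let $\|\cdot\|_*$ be the norm of the domain of the power $3/4$ of the Stokes operator.

\begin{coro}
If $R_2\leq2R_1$ or $\alpha\geq500$, there exist $\epsilon_0,\mu,C>0$, depending on the flow, such that every solution of \eqref{eq.NS} with $\|v(0)-V\|_*\leq\epsilon_0$ satisfies
$$\|v(t)-V\|_*\leq Ce^{-\mu t}\|v(0)-V\|_*,\qquad t\geq0.$$
For arbitrary $R_1,R_2,\alpha$, the same holds for the solutions which are invariant under the rotation of angle $2\pi/n$, for some integer $n\geq2$.
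\end{coro}

Indeed, $\h$ is sectorial with compact resolvent, so by Theorem \ref{thm.result} its spectrum lies in a half-plane $\{\re z>\mu\}$ with $\mu>0$. The map $(u,w)\mapsto\mathbb P(u\cdot\nabla w)$ is bounded from the norm $\|\cdot\|_*$ to $L^2$. These are the hypotheses of the principle of linearized stability \cite[Theorem 5.1.1]{Henry}, whose conclusion is the stated estimate. The $n$-fold symmetry is preserved by \eqref{eq.NS} and involves only the modes $k\in n\Z$, which gives the last assertion.

\subsection{Comments}

\subsubsection{The nonlocal term}
The vorticity of a perturbation is advected and diffused like a passive scalar. It satisfies no boundary condition, but it must be orthogonal to the harmonic functions. In the adjoint problem this constraint becomes an unknown harmonic source term, denoted by $g$ after the change of variables. We normalize it by $\sup|g|=1$.

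\subsubsection{A weight}
By a continuity argument, it is enough to exclude eigenvalues on the imaginary axis. For such an eigenvalue, the kinetic energy $\E$ of the adjoint mode is unchanged if the weight $e^{2t}$ is removed from its definition. We use the weighted form for an upper bound and the unweighted form for a lower bound.

\subsubsection{Multiplier method}
The multiplier is $\bar g$ times a real function which regularizes the inverse of the imaginary potential at its change of sign. It gives $\E<3\pi/2$, for all values of the parameters. On the other hand, the no-slip condition forces the mode to grow away from the wall where $|g|=1$. In that computation a non-local Volterra term is treated as a perturbation, and the smallness is provided by the distance to the wall rather than by a large $k$. We obtain $\E>4.79$, a contradiction. The numerical steps are evaluations of elementary functions and of integrals of polynomials.

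\subsubsection{What is not proved}
For wide gaps our answer is not complete. We do not treat the modes $k=\pm1$ when both $R_2>2R_1$ and $\alpha<500$. The upper bound on $\E$ is still valid there, but our lower bound is too weak.

\section{The proof}

\subsection{First reductions}

\subsubsection{Polar coordinates}
If $u\in X_0$, then $V\cdot\nabla u+u\cdot\nabla V$ is a gradient. Thus $\h$ coincides on $X_0$ with the Stokes operator, which is positive.

Let $k\neq0$ and $\h u=-\lambda u$ with $u=\nabla^\perp(\phi(r)e^{ik\theta})$. We take the curl of the equation, rescale so that $R_1=1$, and conjugate if $kB<0$. With $R=R_2/R_1$, $\beta=|k|\alpha$ and $\Delta_k=\partial_r^2+r^{-1}\partial_r-k^2r^{-2}$, we get
\begin{equation}\label{eq.OS}
\Delta_k\omega=\Big(\Lambda+\frac{i\beta}{r^2}\Big)\omega,\qquad \omega=\Delta_k\phi,\qquad \phi=\phi'=0\ \text{ at }r=1,R,
\end{equation}
where $\re\Lambda=R_1^2\re\lambda/\nu$. We may assume $k\geq1$. We have to show that \eqref{eq.OS} has no nonzero solution with $\re\Lambda\geq0$.

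Let $\omega_1,\omega_2$ solve the first equation in \eqref{eq.OS} with Cauchy data $(1,0)$ and $(0,1)$ at $r=1$, and let $h_1=r^k$, $h_2=r^{-k}$. By Green's formula, the last two conditions in \eqref{eq.OS} can be satisfied if and only if $\int_1^R\omega h_l\,rdr=0$ for $l=1,2$. So the eigenvalues of \eqref{eq.OS} are the zeros of the entire function
\begin{equation}\label{eq.det}
\mathcal D_R(\Lambda)=\det\Big(\int_1^R\omega_jh_l\,rdr\Big)_{1\leq j,l\leq2}.
\end{equation}
If $\mathcal D_R(\Lambda)=0$, some nonzero combination $h$ of $h_1,h_2$ satisfies $\int_1^R\omega_jh\,rdr=0$ for $j=1,2$. Let $\chi$ be the solution of
\begin{equation}\label{eq.chi}
\Delta_k\chi=\Big(\Lambda+\frac{i\beta}{r^2}\Big)\chi+h,\qquad\chi(1)=\chi'(1)=0.
\end{equation}
Green's formula gives $(\chi'\omega_j-\chi\omega_j')(R)=0$ for $j=1,2$, hence $\chi(R)=\chi'(R)=0$.

\subsubsection{Change of variables}
Suppose that $\Lambda=-ic$ with $c\in\R$. We set
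$$r=e^t,\qquad \xi=e^{-t}\chi,\qquad g=e^th,\qquad \kappa=\sqrt{k^2-1},\qquad U(t)=\beta-ce^{2t}.$$
Multiplying \eqref{eq.chi} by $e^t$, we find on an interval $[t_1,t_2]$ of length $L=\log R$
\begin{equation}\label{eq.xi}
\begin{cases}
\xi''+2\xi'-\kappa^2\xi=iU\xi+g,\\
g''-2g'-\kappa^2g=0,\\
\xi=\xi'=0\quad\text{at }t=t_1,t_2.
\end{cases}
\end{equation}

\begin{thm}\label{thm.neutral}
Let $k\geq1$ be an integer, $\beta\geq0$ and $c\in\R$. If $L\leq\log2$, or $k\geq2$, or $\beta\geq500$, then \eqref{eq.xi} has no solution with $g\not\equiv0$.
\end{thm}

\subsubsection{Notations}
In Sections \ref{sec.easy}--\ref{sec.cont} we prove Theorem \ref{thm.neutral} by contradiction. We fix a solution of \eqref{eq.xi} with $g\not\equiv0$, so that $\xi\not\equiv0$. Since
$$(|g|^2)''-2(|g|^2)'=2|g'|^2+2\kappa^2|g|^2\geq0,$$
the maximum principle allows us to normalize
\begin{equation}\label{eq.norm}
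\sup_{[t_1,t_2]}|g|=\max\big(|g(t_1)|,|g(t_2)|\big)=1.
\end{equation}
Integrals with respect to $t$ are taken over $[t_1,t_2]$.

\subsection{Easy cases}\label{sec.easy}

The classical identities of Reynolds--Orr and Synge (see \cite{Synge,DR}) exclude small values of $\beta$, and all the cases where $U$ keeps a constant sign.

\begin{lem}\label{lem.easy}
We have $\beta>0$ and
\begin{equation}\label{eq.synge}
\int U\big(|\xi'|^2+\kappa^2|\xi|^2\big)dt=0.
\end{equation}
Moreover, the length $\delta=(2\beta)^{-1/3}$ satisfies
\begin{equation}\label{eq.delta}
L\geq7.25\,\delta,\qquad\text{and}\qquad\delta\leq0.371\ \text{ if }k\geq2.
\end{equation}
\end{lem}

\begin{proof}
Let $\zeta=\xi''+2\xi'-\kappa^2\xi$ and $J=\int\im(\xi'\bar\xi)dt$. The equation for $g$ gives $\int g\bar\zeta\,dt=0$. We multiply the first equation in \eqref{eq.xi} by $\bar\zeta$ and use $2U-U'=2\beta$:
$$\int|\zeta|^2dt=i\int U\xi\bar\zeta\,dt=-i\int U\big(|\xi'|^2+\kappa^2|\xi|^2\big)dt+2\beta J.$$
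This gives \eqref{eq.synge} and $2\beta J=\int|\zeta|^2dt>0$. Hence $\beta>0$ and $J>0$.

The symbol of the operator $\xi\mapsto\zeta$ has squared modulus $(\tau^2+\kappa^2)^2+4\tau^2\geq\tau^4$. We extend $\xi$ by zero and apply Plancherel's formula and Lemma \ref{lem.fourier}:
$$2\beta J\geq\int|\xi''|^2dt\geq1.55\,(2\pi/L)^3J.$$
Since $2\pi\cdot1.55^{1/3}>7.25$, the first bound in \eqref{eq.delta} follows. If $k\geq2$, we use $\tau^4\geq\frac32\tau^2-\frac9{16}$ to get
$$(\tau^2+\kappa^2)^2+4\tau^2\geq\tau^4+10\tau^2+9\geq\tfrac{23}{2}\tau^2+\tfrac{135}{16}\geq19.7\,|\tau|.$$
Therefore $2\beta\geq19.7$, which implies $\delta\leq0.371$.
\end{proof}

By \eqref{eq.synge}, $U$ changes sign in $(t_1,t_2)$. After a translation in $t$, we may assume that $U=\beta(1-e^{2t})$. Then \eqref{eq.synge} gives two expressions for the normalized energy
\begin{equation}\label{eq.E}
\E:=2\beta\int\big(|\xi'|^2+\kappa^2|\xi|^2\big)dt=2\beta\int e^{2t}\big(|\xi'|^2+\kappa^2|\xi|^2\big)dt.
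\end{equation}
By \eqref{eq.delta}, each of the conditions $L\leq\log2$ and $\beta\geq500$ implies $\delta\leq0.1$. From now on we thus have
\begin{equation}\label{eq.hyp}
k\geq2,\qquad\text{or}\qquad k=1\ \text{ and }\ \delta\leq0.1.
\end{equation}

\subsection{Nontrivial cases}

\subsubsection{Plan}
We first prove that $\E<3\pi/2<4.72$. Then we write an equation near the walls and, according to \eqref{eq.norm}, we discuss two cases. If $|g(t_2)|=1$, we show that $\E>5.2$. If $|g(t_1)|=1$, we show that $\E>4.79$.

\subsubsection{The multiplier estimate}

\begin{prop}\label{prop.upper}
We have $\E<3\pi/2$.
\end{prop}

\begin{proof}
{\bf a. Definition of the multiplier.} Let $\rho=e^{2t}$, $z=4\rho\xi$ and $b=\beta/4$. In this proof, derivatives and integrals are taken with respect to $\rho\in[e^{2t_1},e^{2t_2}]$. The system \eqref{eq.xi} becomes
\begin{equation}\label{eq.z}
z''-Qz=i\Upsilon z+\frac g\rho,\qquad g''=Qg,\qquad\text{where }\ Q=\frac{\kappa^2}{4\rho^2},\quad\Upsilon=\frac{b(1-\rho)}{\rho^2},
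\end{equation}
and $z,z'$ vanish at both ends. Since $z'=2(\partial_t\xi+2\xi)$, an integration by parts and the second expression in \eqref{eq.E} give
$$N^2:=\int\big(|z'|^2+Q|z|^2\big)=\E/b.$$
Lemma \ref{lem.Z} provides a function $Z$ on $(0,+\infty)$ such that
$$Z''=i\Upsilon Z+\frac1\rho,\qquad b\int_0^\infty|Z'|^2<\pi.$$
We write $Z=Z_1+iZ_2$ with $Z_1,Z_2$ real, so that $\rho^{-1}=Z_1''+\Upsilon Z_2$. The multiplier is $Z_2\bar g$.

\smallskip
\noindent{\bf b. Computations.} Multiplying \eqref{eq.z} by $\bar z$ and taking the real part, we get
$$N^2=-\re\int\frac{\bar gz}{\rho}=-\re\int(Z_1''+\Upsilon Z_2)\bar gz.$$
Now we multiply \eqref{eq.z} by $Z_2\bar g$ and take the imaginary part. The source term disappears, because $Z_2|g|^2/\rho$ is real. Since $\bar g(z''-Qz)=(\bar gz'-\bar g'z)'$, we find
$$\re\int\Upsilon Z_2\bar gz=-\im\int Z_2'(\bar gz'-\bar g'z).$$
These two identities imply
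\begin{equation}\label{eq.N}
N^2=\re\int\big(\overline{Z'}\,\bar gz'+Z'\bar g'z\big)\leq\int|Z'|\big(|g||z'|+|g'||z|\big).
\end{equation}
For $\epsilon>0$, the function $\varphi=1+\epsilon-|g|^2$ is positive, and $-\varphi''\geq2|g'|^2$ by \eqref{eq.z}. Expanding $\int|z'-z\varphi'/\varphi|^2\geq0$, we obtain
\begin{equation}\label{eq.hardy}
2\int\frac{|g'|^2}{\varphi}|z|^2\leq\int\frac{-\varphi''}{\varphi}|z|^2\leq\int|z'|^2.
\end{equation}
By the Cauchy--Schwarz inequality in $\R^2$,
$$\int\big(|g||z'|+|g'||z|\big)^2\leq\int\big(|g|^2+\varphi\big)\Big(|z'|^2+\frac{|g'|^2}{\varphi}|z|^2\Big)\leq\frac32(1+\epsilon)N^2.$$
We let $\epsilon\to0$ and return to \eqref{eq.N}. This gives $N^2\leq\frac32\int_0^\infty|Z'|^2$, hence $\E<3\pi/2$.
\end{proof}

The use of a trial function in \eqref{eq.N} is in the spirit of the variational principles for convection-diffusion problems \cite{FP}. The inequality \eqref{eq.hardy} is a one-dimensional relative of Uchiyama's lemma on bounded subharmonic functions.

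\subsubsection{The equation near a wall}\label{sec.wall}
Let $\varsigma=1$ for the inner wall and $\varsigma=-1$ for the outer wall. We use the variable $x\in[0,4]$ defined by $t=t_1+\delta x$ in the first case, and by $t=t_2-\delta x$ in the second. Let $d$ be the distance from $t$ to the opposite endpoint, so that
\begin{equation}\label{eq.d}
d=L-\delta x\geq\delta(7.25-x).
\end{equation}
We set
$$p=k\coth kd,\qquad\sigma=\frac{k}{\sinh kd},\qquad\eta=\xi'+(1+\varsigma p)\xi,$$
and we note that $p^2-k^2=\sigma^2$.

\begin{lem}\label{lem.wall}
Suppose that $|g|=1$ at the chosen wall. Then $X=\delta^{-2}\xi$ and $Y=\varsigma\delta^{-1}\eta$, as functions of $x$, satisfy
\begin{equation}\label{eq.XY}
\begin{gathered}
X'+qX=Y,\qquad Y''=(m+iW)Y-i\varsigma X+F,\\
X(0)=Y(0)=0,\qquad|Y'(0)|=1,
\end{gathered}
\end{equation}
where $W$ is real, $q=\delta(p+\varsigma)\geq0$, and
\begin{equation}\label{eq.mS}
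m=\delta^2\big((p-\varsigma)^2+\sigma^2\big),\qquad|F|\leq S:=\delta\sigma e^{-\varsigma d}.
\end{equation}
\end{lem}

\begin{proof}
We perform a Darboux transformation in the variable $t$. Let $\chi=e^t\xi$, $h=e^{-t}g$, $h_0=\sinh kd$ and $P=h_0'/h_0=-\varsigma p$. Then $h''=k^2h$ and $P'=k^2-P^2$. The function $\Psi=\chi'-P\chi=e^t\eta$ satisfies
$$\Psi'+P\Psi=\chi''-k^2\chi=iU\chi+e^{2t}h.$$
We apply $\partial_t-P-2$ and use $U'-2U=-2\beta$:
$$\Psi''-2\Psi'+(k^2-2P^2-2P)\Psi=iU\Psi-2i\beta\chi+e^{2t}(h'-Ph).$$
In terms of $\eta$, this is
$$\eta''=\big((1+P)^2+P^2-k^2+iU\big)\eta-2i\beta\xi+e^t(h'-Ph).$$
The Wronskian $h_0(h'-Ph)$ is constant. Evaluating it at the opposite endpoint, where $|g|\leq1$, we get $e^t|h'-Ph|\leq\sigma e^{-\varsigma d}$. At the chosen wall, $\eta=0$ and $\eta'=\xi''=g$. Since $2\beta\delta^3=1$, the lemma follows by rescaling.
\end{proof}

The lower bound for the solutions of \eqref{eq.XY} that we shall use is Lemma \ref{lem.growth}.

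\subsubsection{Case 1: $|g(t_2)|=1$}

\begin{prop}\label{prop.outer}
If $|g(t_2)|=1$, then $\E>5.2$.
\end{prop}

\begin{proof}
Here $\varsigma=-1$ and $\partial_tp=k^2-p^2$. We integrate by parts, with no boundary term since $\xi$ vanishes to second order at both ends. As $p\geq1$,
$$\int|\eta|^2dt=\int\big(|\xi'|^2+(k^2+1-2p)|\xi|^2\big)dt\leq\int\big(|\xi'|^2+\kappa^2|\xi|^2\big)dt.$$
Therefore
\begin{equation}\label{eq.outer}
\E\geq\int_0^4|Y|^2dx.
\end{equation}
We claim that
\begin{gather}
\label{eq.S1}S-m\leq0.18,\qquad S-2.5\,m\leq0.1,\\
\label{eq.S2}S\leq0.262+0.02x\ \text{ on }[0,1.2],\qquad S\leq0.262+0.07x\ \text{ on }[0,4].
\end{gather}

Suppose first that $k=1$, so that $\delta\leq0.1$. Then $S=\delta(1+\coth d)\geq2\delta$ and $m=2S^2-2\delta S$. Thus $m\geq2S^2-0.2S$ and $m\geq S^2$, and maximizing in $S$ gives \eqref{eq.S1}. Since $v\coth v$ is increasing, \eqref{eq.d} implies
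$$S\leq0.1\big(1+\coth(0.725-0.1x)\big).$$
The right-hand side is convex in $x$. At $x=0,\,1.2,\,4$ it is less than $0.262,\,0.286,\,0.42$ respectively, which gives \eqref{eq.S2}.

Suppose now that $k\geq2$. Then $\cosh kd+k^{-1}\sinh kd\geq\frac34e^{2d}$, so that
$$\frac{m}{S^2}=e^{-2d}\Big(\big(\cosh kd+k^{-1}\sinh kd\big)^2+1\Big)\geq\frac{9}{16}e^{2d}+e^{-2d}\geq\frac32.$$
This gives \eqref{eq.S1}. Moreover,
$$S\leq\frac{2\delta e^d}{\sinh2d}=\frac{\delta(1+\tanh d)}{\sinh d}\leq\frac\delta d\cdot\frac{1+\min(d,1)}{1+d^2/6}\leq\frac{12}{7(7.25-x)}.$$
The last function is convex. At $x=0,\,1.2,\,4$ it is less than $0.24,\,0.284,\,0.53$, and \eqref{eq.S2} follows.

By \eqref{eq.S1}, \eqref{eq.S2} and Lemma \ref{lem.profile}, we can apply Lemma \ref{lem.growth} with the polynomial $y$ in \eqref{eq.y}. Then \eqref{eq.outer} and \eqref{eq.inty} give $\E>5.2$.
\end{proof}

\subsection{Nontrivial cases, continued}\label{sec.cont}

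\subsubsection{Case 2: $|g(t_1)|=1$}

\begin{prop}\label{prop.inner}
If $|g(t_1)|=1$, then $\E>4.79$.
\end{prop}

Here $\varsigma=1$. We denote by $\|\cdot\|$ the norm of $L^2(0,4)$, and we set
\begin{equation}\label{eq.S0}
f(x)=x-\frac{x^7}{4^6},\qquad S_0=S(0)=\frac\delta L\cdot\frac{kL}{\sinh kL}\,e^{-L}.
\end{equation}
Note that $S_0\leq\delta/L<0.138$.

\begin{lem}\label{lem.inner}
We have $\int_0^4f|Y|dx\geq11.37-19.2\,S_0$.
\end{lem}

\begin{proof}
The derivative of $S$ with respect to $x$ is $S'=\delta^2(p+1)\sigma e^{-d}$. Let us check that
\begin{equation}\label{eq.Sprime}
S'\leq m\qquad\text{and}\qquad S'\leq1/4.
\end{equation}
If $k=1$, then $\sigma e^{-d}=p-1$ and $S'=\delta^2\sigma^2\leq m$. If $k\geq2$, then $T=1/p\leq\min(d,1/2)$, and
$$\frac{p+1}{p-1}e^{-d}\leq\frac{1+T}{1-T}e^{-T}\leq3e^{-1/2}<2.$$
Hence $S'\leq2\delta^2(p-1)\sigma\leq m$. For every $k$, writing $v=kd$ and using $v\coth v\leq1+v$, we have
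$$d^2(p+1)\sigma e^{-d}\leq\frac{1+v}{1+v^2/6}+de^{-d}\leq2.4.$$
So $S'\leq2.4/3.25^2<1/4$ by \eqref{eq.d}, and \eqref{eq.Sprime} is proved.

The three functions $d\sigma$, $p+1$ and $e^{-d}$ decrease with $d$. Thus $d(s)S'(s)\leq d(x)S'(x)$ for $s\leq x$, and
$$S(x)-S_0\leq S'(x)\int_0^x\Big(1-\frac{\delta(x-s)}{L}\Big)ds\leq S'(x)\,y(x),\qquad y(x):=x-\frac{S_0}{2}x^2.$$
With \eqref{eq.Sprime}, this shows that Lemma \ref{lem.growth} applies with the constant function $E=S_0$. We get $|Y|\geq f-S_0x^2/2$. Finally, $\|f\|^2=512/45>11.37$ and $\int_0^4x^2f\,dx=38.4$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.inner}]
Let $\tilde p=\kappa\coth\kappa d$, with $\tilde p=1/d$ if $k=1$. Since $\partial_t\tilde p=\tilde p^2-\kappa^2$, we have
$$\int|\xi'+\tilde p\xi|^2dt=\int\big(|\xi'|^2+\kappa^2|\xi|^2\big)dt.$$
So the function $\widetilde Y=X'+\delta\tilde pX$ satisfies
\begin{equation}\label{eq.Ytilde}
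\|\widetilde Y\|^2\leq\E,\qquad Y=\widetilde Y+\delta(1+p-\tilde p)X.
\end{equation}
The derivative of $v\coth v$ lies in $[0,1]$, and $\coth d-1/d\leq d/3$. Hence $0\leq\delta(1+p-\tilde p)\leq c_0$, where
\begin{equation}\label{eq.c0}
c_0=\delta\min(2,1+L/3)\ \text{ if }k=1,\qquad c_0=(3-\sqrt3)\,\delta\ \text{ if }k\geq2.
\end{equation}

\noindent{\it Step 1: $k=1$ or $L\leq1.3$.} Let $f_1(x)=\int_x^4f$. Since $|X(x)|\leq\int_0^x|\widetilde Y|$, we get from \eqref{eq.Ytilde}
$$\int_0^4f|Y|dx\leq\int_0^4(f+c_0f_1)|\widetilde Y|dx\leq\|f+c_0f_1\|\,\E^{1/2}.$$
We have $f_1(4u)=6-8u^2+2u^8$, so that $2\int_0^4ff_1dx=f_1(0)^2=36$ and $\|f_1\|^2<67.2$. By Lemma \ref{lem.inner},
\begin{equation}\label{eq.table}
\E\geq\frac{(11.37-19.2\,S_0)^2}{11.38+36\,c_0+67.2\,c_0^2}.
\end{equation}
The following bounds result from \eqref{eq.delta}, \eqref{eq.hyp}, \eqref{eq.S0}, \eqref{eq.c0} and \eqref{eq.table}.
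$$
\begin{array}{l|c|c|c}
&S_0\leq&c_0\leq&\E\geq\\ \hline
L\leq0.5&0.138&0.088&5.04\\
0.5\leq L\leq0.9&0.084&0.160&5.04\\
L\geq0.9,\quad k=1&0.057&0.200&4.96\\
0.9\leq L\leq1.3,\quad k\geq2&0.035&0.228&4.95
\end{array}
$$

\noindent{\it Step 2: $k\geq2$ and $L\geq1.3$.} Now $S_0\leq0.015$, and Lemma \ref{lem.inner} gives
\begin{equation}\label{eq.Ylow}
\|Y\|^2\geq11.082^2/11.38>10.79.
\end{equation}
Let $G$ solve $G'+\sqrt3\,\delta G=|\widetilde Y|$ with $G(0)=0$. As $\tilde p\geq\sqrt3$, we have $|X|\leq G$. Then $|Y|\leq G'+3\delta G$ by \eqref{eq.Ytilde} and \eqref{eq.c0}. Consequently
\begin{align*}
\|Y\|^2&\leq\|G'\|^2+3\delta G(4)^2+9\delta^2\|G\|^2,\\
\|\widetilde Y\|^2&=\|G'\|^2+\sqrt3\,\delta G(4)^2+3\delta^2\|G\|^2.
\end{align*}
Expanding $\|G'-\frac12\cot(x/2)G\|^2\geq0$ and using $-2\cot2<1$, we get $\|G\|^2\leq4\|G'\|^2+G(4)^2$. It follows that
$$\frac94\|\widetilde Y\|^2-\|Y\|^2\geq\Big(\frac54-9\delta^2\Big)\|G'\|^2+\delta\Big(\frac{9\sqrt3}{4}-3-\frac94\delta\Big)G(4)^2.$$
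Both coefficients are positive, because $\delta\leq0.371$. Hence $\E\geq\frac49\|Y\|^2>4.79$ by \eqref{eq.Ylow}.
\end{proof}

\subsection{End of the proof of Theorem \ref{thm.result}}

By \eqref{eq.norm}, one of Propositions \ref{prop.outer} and \ref{prop.inner} applies, and it contradicts Proposition \ref{prop.upper}. This proves Theorem \ref{thm.neutral}.

We now fix $k\geq1$ and $\beta=k\alpha$, and we let $R$ vary in $(1,R_2/R_1]$. Under any of the conditions (i), (ii), (iii), Theorem \ref{thm.neutral} applies for all these values of $R$. So the function $\mathcal D_R$ in \eqref{eq.det} has no zero on the imaginary axis.

Let $\phi\not\equiv0$ solve \eqref{eq.OS}, and set
$$I_1=\int_1^R\Big(|\phi'|^2+\frac{k^2}{r^2}|\phi|^2\Big)rdr,\qquad I_2=\int_1^R|\Delta_k\phi|^2rdr.$$
Multiplying \eqref{eq.OS} by $r\bar\phi$ and integrating by parts, we find
$$|I_2+\Lambda I_1|=\beta\,\Big|\int_1^Rr^{-2}\bar\phi\,\Delta_k\phi\,rdr\Big|\leq2\beta I_1.$$
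If $\re\Lambda\geq0$, this implies $|\Lambda|\leq2\beta$ and $I_2\leq2\beta I_1$. Thus $\mathcal D_R$ does not vanish on the boundary of the half-disk $\{\re\Lambda>0,\ |\Lambda|<2\beta+1\}$, and this half-disk contains all its zeros with $\re\Lambda\geq0$. Since $\mathcal D_R$ depends continuously on $R$, the argument principle shows that the number of these zeros is independent of $R$.

The ratio $I_2/I_1$ is at least the first Dirichlet eigenvalue of the annulus $\{1<|x|<R\}$, which tends to $+\infty$ as $R\to1$. So there is no such zero for $R$ close to $1$, and therefore none for $R=R_2/R_1$. This proves Theorem \ref{thm.result}.\qed

\section{Appendix}

\subsection{The profile of the multiplier}

The function below is of Lommel type. It plays the role that Scorer's function plays in a plane critical layer.

\begin{lem}\label{lem.Z}
For every $b>0$, there exists $Z\in C^\infty((0,+\infty))$ such that
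$$Z''=\frac{ib(1-\rho)}{\rho^2}Z+\frac1\rho,\qquad b\int_0^\infty|Z'|^2d\rho\leq\frac\pi2+\arctan4b<\pi.$$
\end{lem}

\begin{proof}
Let $\zeta=\frac12\sqrt{1+4ib}$ and $s=\zeta-\frac12$, so that $\re s>0$ and $s(s+1)=ib$. With $\log(-ib)=\log b-i\pi/2$, we define
$$M(u)=\frac ib\,\frac{\pi}{\sin\pi u}\,\frac{\Gamma(1+s+u)}{\Gamma(1+s-u)}\,(-ib)^{-u}.$$
In the strip $|\re u|<1$, the only pole of $M$ is $u=0$, with residue $i/b$. By Stirling's formula, $M$ decays exponentially there as $|\im u|\to\infty$. Moreover
\begin{equation}\label{eq.rec}
\big(u(u+1)-ib\big)M(u)=(u-s)(u+1+s)M(u)=-ibM(u+1).
\end{equation}
Let $Z_{[a]}(\rho)=\frac1{2\pi i}\int_{\re u=a}M(u)\rho^{-u}du$ and $Z=Z_{[-1/2]}$. By the residue theorem,
$$Z=Z_{[-3/4]}=Z_{[1/2]}-i/b.$$
Then \eqref{eq.rec} gives $\rho^2Z''-ibZ=-ib\rho Z_{[1/2]}=-ib\rho Z+\rho$, which is the required equation.

The same formulas show that $Z$ and $\rho Z'$ are $O(\rho^{3/4})$ as $\rho\to0$, and that $Z+i/b$ and $\rho Z'$ are $O(\rho^{-1/2})$ as $\rho\to\infty$. We may thus multiply the equation by $\bar Z$ and integrate by parts. By Mellin inversion and dominated convergence,
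$$\int_0^\infty|Z'|^2d\rho=-\int_0^\infty\re Z\,\frac{d\rho}{\rho}=-\lim_{u\to0^-}\re M(u)=\frac1b\Big(\frac\pi2+2\im\frac{\Gamma'}{\Gamma}\big(\zeta+\tfrac12\big)\Big).$$
Binet's formula and the duplication formula give
$$\frac{\Gamma'}{\Gamma}\big(\zeta+\tfrac12\big)=\log\zeta+2\int_0^\infty\frac{v\,dv}{(v^2+\zeta^2)(e^{2\pi v}+1)}.$$
The integral has negative imaginary part, because $\im\zeta^2>0$. Since $2\arg\zeta=\arctan4b$, the lemma is proved.
\end{proof}

\subsection{A growth lemma}

The next result refines Kato's inequality. The Volterra term $X$ can decrease $|Y|$ only if the phase of $Y$ turns, and a turning phase makes $|Y|$ more convex.

\begin{lem}\label{lem.growth}
Let $X,Y$ be smooth solutions of \eqref{eq.XY} on $[0,4]$, with $q\geq0$, $m\geq0$, $W$ real and $|F|\leq S$. Let $E\geq0$ be continuous and non-increasing, and let $y''=-E$, $y(0)=0$, $y'(0)=1$. Suppose that on $[0,4]$
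\begin{equation}\label{eq.growth}
y\geq\frac x4,\qquad S\leq E+\frac y4,\qquad S\leq E+my.
\end{equation}
Then $|Y(x)|\geq y(x)-x^7/4^6$ on $[0,4]$.
\end{lem}

\begin{proof}
{\it Step 1.} Let $a(x)=1-y(x)/x=\int_0^x(1-s/x)E(s)ds$. Then $0\leq a\leq3/4$, the function $a$ is non-decreasing, and $a(x)/x$ is non-increasing. Let $\ell\in(0,4]$ be defined by $1-a(\ell)=(\ell/4)^6$. There is nothing to prove for $x\geq\ell$. We set
$$\varrho=|Y|,\qquad w=\frac\varrho x+a,\qquad w_*(x)=\max_{[0,x]}w,\qquad D=1-\frac{w}{w_*}.$$
These functions are continuous, with $w(0)=1$, $w_*\geq1$ and $D\geq0$. The inequality
\begin{equation}\label{eq.boot}
\varrho\geq0.99\,x\,(w_*-a)\big(1-(x/\ell)^6\big)
\end{equation}
holds near $x=0$. We assume that it holds on $[0,x_1]$ with $x_1<\ell$, and we work on this interval.

{\it Step 2.} Since $Y/x$ is smooth and does not vanish, we can write $Y=\varrho e^{i\vartheta}$ with $\vartheta$ smooth. The function $j=\im(Xe^{-i\vartheta})$ satisfies $j'+qj=-\vartheta'\re(Xe^{-i\vartheta})$. Therefore
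$$|X(x)|\leq\int_0^x\varrho\,ds,\qquad|j(x)|\leq\int_0^x|\vartheta'||X|\,ds.$$
By \eqref{eq.growth}, we have $S-m\varrho\leq E+\frac14(y-\varrho)_+$. Also $y-\varrho=x(1-w)\leq xw_*D$. Taking the real part of $Y''e^{-i\vartheta}$, we get
$$(xw)''=\varrho''+E\geq\vartheta'^2\varrho-|j|-\tfrac14xw_*D.$$
We multiply by $x$, integrate, and minimize pointwise in $|\vartheta'|$:
\begin{align}
\notag x^2w'(x)&\geq\int_0^x\Big(s\varrho\,\vartheta'^2-\frac{x^2-s^2}{2}|\vartheta'||X|\Big)ds-\frac{w_*(x)}{4}\int_0^xs^2D\,ds\\
\label{eq.w}&\geq-\int_0^x\frac{(x^2-s^2)^2|X|^2}{16\,s\varrho}\,ds-\frac{w_*(x)}{4}\int_0^xs^2D\,ds.
\end{align}
As $a(x)/x$ is non-increasing, we have $|X|\leq\frac12x^2(w_*-\frac23a)$. As $a\leq3/4$ and $w_*\geq1$, we have $(w_*-\frac23a)^2\leq w_*(w_*-a)$. With \eqref{eq.boot}, this gives for $s<x$
$$\frac{|X(s)|^2}{\varrho(s)}\leq\frac{w_*(x)\,s^3}{3.96\,\big(1-(s/x)^6\big)}.$$
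Moreover
$$\int_0^1\frac{u^2(1-u^2)^2}{1-u^6}du=\frac{\sqrt3\,\pi-\log3}{4}-1<0.0858,\qquad\frac{0.0858}{16\cdot3.96}<\frac{5.55}{4^6}.$$
So \eqref{eq.w} implies
$$w'(x)\geq-w_*(x)\Big(\frac{5.55}{4^6}x^5+\frac1{4x^2}\int_0^xs^2D\,ds\Big).$$

{\it Step 3.} Given $x$, choose $x_0\leq x$ such that $w(x_0)=w_*(x)$. The function $w_*$ is constant on $[x_0,x]$, and integrating over this interval we obtain
$$D(x)\leq\int_0^x\Big(\frac{5.55}{4^6}v^5+\frac1{4v^2}\int_0^vs^2D(s)ds\Big)dv.$$
The function $(x/4)^6$ satisfies the reverse inequality, since $5.55+v^2/36<6$ for $v\leq4$. By Gronwall's lemma, $D\leq(x/4)^6$. Hence
\begin{equation}\label{eq.end}
\frac\varrho x\geq w_*\big(1-(x/4)^6\big)-a\geq(w_*-a)\big(1-(x/\ell)^6\big),
\end{equation}
where we used $w_*(\ell/4)^6=w_*(1-a(\ell))\leq w_*-a$. This improves \eqref{eq.boot} strictly, so by continuity \eqref{eq.end} holds on $(0,\ell)$. Its first inequality and $w_*\geq1$ give the result.
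\end{proof}

\subsection{Some inequalities}

\begin{lem}\label{lem.fourier}
For $\xi\in H^2_0(0,L)$, we have
$$\int_0^L|\xi''|^2dt\geq1.55\,\Big(\frac{2\pi}{L}\Big)^3\int_0^L\im(\xi'\bar\xi)dt.$$
\end{lem}

\begin{proof}
Write $\xi'=\sum a_ne^{2\pi int/L}$. The boundary conditions give $a_0=0$ and $\sum a_n=0$. We have to prove that $\sum_{n\neq0}\mu_n|a_n|^2\geq0$, where $\mu_n=n^2-1.55/n$. The only negative coefficient is $\mu_1=-0.55$, and
$$\sum_{n\neq0,1}\frac1{\mu_n}=\frac1{2.55}+\sum_{n\geq2}\frac{2n^4}{n^6-1.55^2}\leq\frac1{2.55}+\frac{2(\pi^2/6-1)}{1-1.55^2/64}<1.74.$$
By the Cauchy--Schwarz inequality, $|a_1|^2\leq1.74\sum_{n\neq0,1}\mu_n|a_n|^2$. We conclude since $0.55\cdot1.74<1$.
\end{proof}

\begin{lem}\label{lem.profile}
Suppose that $S$ and $m$ satisfy \eqref{eq.S1} and \eqref{eq.S2}. Then
\begin{equation}\label{eq.y}
y=x-0.135x^2+0.0125x^3-0.00075x^4,\qquad E=0.27-0.075x+0.009x^2
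\end{equation}
satisfy the assumptions of Lemma \ref{lem.growth}. Moreover, $y-x^7/4^6\geq0$ on $[0,3.6]$ and
\begin{equation}\label{eq.inty}
\int_0^{3.6}\Big(y-\frac{x^7}{4^6}\Big)^2dx>5.2.
\end{equation}
\end{lem}

\begin{proof}
On $[0,4]$, the function $E=-y''$ is positive and decreasing. The function $y$ is concave, and it is increasing because $y'(4)=0.328$. We have $y(1.2)>1.02$ and $y(4)=2.448$. So $y\geq0.85x$ on $[0,1.2]$, and $0.6x\leq y\leq2.5$ on $[0,4]$. In particular $E+y/4\geq0.27+0.075x\geq S$.

It remains to check that $S-my\leq E$. If $y\leq1$, then $x\leq1.2$ and
$$S-my=(1-y)S+y(S-m)\leq0.18+(0.082+0.02x)(1-0.85x).$$
The difference between $E$ and the right-hand side is $0.008-0.0253x+0.026x^2$, which is positive. If $1\leq y\leq2.5$, interpolation between the two bounds in \eqref{eq.S1} gives $S-my\leq\frac7{30}-\frac4{75}y$. On the other hand,
$$E+\tfrac4{75}y\geq0.27-0.0217x+0.0018x^2+0.0005x^3\geq0.2339>\tfrac7{30},$$
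where we bounded $x^2$ and $x^3$ from below by their tangents at $x=2.8$.

Finally, for $x=4u$ we have $y-x^7/4^6=4u\,\Theta(u)$, with
$$\Theta(u)=1-0.54u+0.2u^2-0.048u^3-u^6.$$
This function is decreasing, and $\Theta(0.9)>0.1$. Its square is
\begin{align*}
\Theta^2={}&1-1.08u+0.6916u^2-0.312u^3+0.09184u^4-0.0192u^5\\
&-1.997696u^6+1.08u^7-0.4u^8+0.096u^9+u^{12}.
\end{align*}
Integrating term by term, we find $\int_0^{0.9}u^2\Theta^2du>0.0813$. Since $64\cdot0.0813>5.2$, this proves \eqref{eq.inty}.
\end{proof}

\end{document}
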